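# Fano hosts for exceptional collections, and a phantom on a toric Fano variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let 𝔽 be the blow-up of ℙ² at a point. We prove that a proper category generated by an exceptional collection embeds into Dᵇ(𝔽ⁿ) for some n if and only if it is defined over ℚ̄. This solves Bondal's Fano visitor problem for all varieties over ℚ̄ with a full exceptional collection, including all smooth projective toric varieties. It also shows that a smooth Fano variety can contain a phantom. One step of the proof resembles the barycentric division of Brauer graphs of Erdmann and Skowroński.

## 1. Introduction

### The problems and previous results

A smooth projective complex variety X is a *Fano visitor* if Dᵇ(X) embeds fully faithfully into Dᵇ(Y) for a smooth Fano variety Y, called a *host*. Bondal asked whether every X is a Fano visitor; see [KKLL]. Known cases include complete intersections [KKLL], curves [Na, FK] and general Enriques surfaces [Ku]. Kiem and Lee [KiL] obtained further cases by allowing orbifold hosts. Orlov [Or] embedded every proper category with a full exceptional collection into the derived category of a tower of projective bundles, but such towers need not be Fano.

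A related problem is whether a smooth Fano variety can contain a *phantom*: a nonzero admissible subcategory with zero Grothendieck group and zero Hochschild homology. Phantoms exist on varieties of general type [GO], on a rational surface [Kr] and on Fano orbifolds [KiL]. They do not exist on del Pezzo surfaces [Pi]. Kiem and Lee pointed out the absence of examples on Fano varieties, and I know of none found since.

### Results

A dg category is *directed* if it has finitely many objects and finite-dimensional total cohomology, all endomorphism complexes equal the ground field, and for some ordering of the objects all backward morphism complexes vanish. The subcategory generated by an exceptional collection on a smooth projective variety is perf 𝓔 for a directed 𝓔. Embeddings are understood at the dg level.

Let 𝔽 be the blow-up of ℙ² at a point. Its powers 𝔽ⁿ are smooth toric Fano varieties.

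**Theorem A.** *Let 𝓔 be a directed dg category over ℂ. Then perf 𝓔 embeds fully faithfully into Dᵇ(𝔽ⁿ) for some n if and only if 𝓔 is, up to quasi-equivalence, defined over ℚ̄.*

**Corollary B.** *Every smooth projective complex variety that is defined over ℚ̄ and has a full exceptional collection is a Fano visitor, with host 𝔽ⁿ. This includes all smooth projective toric varieties and all smooth projective rational surfaces defined over ℚ̄.*

**Corollary C.** *For all large n, the category Dᵇ(𝔽ⁿ) contains a phantom.*

For ordinary algebras the method gives more. Write k2ⁿ for the incidence algebra of the Boolean lattice of rank n.

**Theorem D.** *Let k have characteristic zero, and let A be a finite-dimensional bound quiver k-algebra whose relations have rational coefficients. For all large n there is a tilting k2ⁿ-module T such that A ≅ eBe for an idempotent e of B = End(T). Consequently, A is an idempotent subalgebra of*

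1. *a fractionally Calabi–Yau algebra of finite global dimension;*
2. *a periodic algebra;*
3. *a d-representation-finite algebra of global dimension at most d, for every large d.*

Erdmann and Skowroński [ES] proved (2) for Brauer graph algebras, with period four and in every characteristic. Tomonaga [To] showed that d-representation-finite algebras can have oriented cycles, answering a question of Herschend, Iyama and Oppermann. Part (3) shows that they contain arbitrary rational bound quiver algebras.

Bondal's problem in full generality is not settled here. By Theorem A, exceptional collections with transcendental moduli require other hosts.

### Method

The key idea of [ES] is to add vertices to an algebra by barycentric division of its Brauer graph. The enlarged algebra has a standard triangulated form, and the original algebra survives inside it.

We take from [ES] the aim of placing a given algebra inside a standard one. We realize a projective resolution by simplicial complexes and add vertices indexed by simplices, so that all relations become commutativity relations (§§4–5). Barycentric subdivision then places the resulting poset inside a Boolean lattice (§3), which is realized by line bundles on 𝔽ⁿ. Section 6 passes from ℚ to ℚ̄ and proves A–C. Section 7 proves D.

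## 2. Subdivisions

In §§2–5, a *category* is ℚ-linear, with finitely many objects and finite-dimensional morphism spaces. A *module* is a contravariant functor to finite-dimensional vector spaces, and a *left module* is a covariant one. Put P_a = 𝒜(−,a), and identify add 𝒜 with the category of projective modules. Directed categories have finite global dimension.

For a left module N, let 𝒜⟨N⟩ be 𝒜 with one new object ω, where

End(ω) = ℚ, Hom(ω,a) = N(a), Hom(a,ω) = 0.

The theory of projective covers gives the following selection principle.

**(†)** If a finite sum of indecomposable projectives maps onto a projective module Z, then some subsum maps isomorphically onto Z.

Indeed, choose a subsum that induces an isomorphism on tops.

A linear functor π: ℬ → add 𝒜 gives an exact restriction functor π^*. It also extends termwise to a functor π_! on perfect complexes, and

RHom_ℬ(X, π^*V) = RHom_𝒜(π_!X, V).  (1)

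A module M is *self-orthogonal* if Extⁱ(M,M) = 0 for all i > 0. A *chain* over ℬ is a sequence of self-orthogonal modules M₀ = ⊕_b P_b, M₁, …, M_s with exact sequences

0 → M′ → M″ → M_{j+1} → 0, where M′, M″ ∈ add M_j.

All terms of a chain have finite projective dimension.

**Definition.** The pair (ℬ,π) is a *subdivision* of 𝒜 if there is a chain over ℬ such that:

- **(S1)** every π_!M_j is isomorphic to a projective module in degree zero;
- **(S2)** add M_s = add(⊕_a π^*P_a), and every counit π_!π^*P_a → P_a is invertible.

The counit is then invertible on all perfect complexes. By (1), **π^* embeds perf 𝒜 fully faithfully into perf ℬ**.

To check the counit condition at a, it suffices to find a perfect X and an isomorphism π_!X → P_a whose adjoint X → π^*P_a is also an isomorphism.

**Lemma 1.** *A composite of subdivisions is a subdivision.*

*Proof.* Let (𝒞,ρ) subdivide ℬ, and let (M_j) be a chain for (ℬ,π). The functor ρ^* is exact and preserves Ext groups between perfect modules. Hence the modules ρ^*M_j continue the chain for ρ. Both conditions follow from ρ_!ρ^*M_j ≅ M_j and the fact that π_! preserves projectives. ∎

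**Lemma 2.** *Let π: ℬ → add 𝒜 be a functor. Suppose that for each object a there are morphisms f: w → b and g: w → z in add ℬ such that πb = a, πg is invertible, and*

0 → w → b ⊕ z → π^*P_a → 0

*is exact. Here the first map is (f,−g), and the second is adjoint to (1, πf∘(πg)⁻¹). Then π is a subdivision.*

*Proof.* The complex π_!π^*P_a is the cone of πw → a ⊕ πz. Since πg is invertible, the counit maps this cone isomorphically to P_a. By (1), M₁ = ⊕π^*P_a is self-orthogonal. So M₀, M₁ is the required chain. ∎

We allow w = z = 0, which covers the case π^*P_a = P_b.

**Lemma 3.** *Suppose the objects of 𝒜 are split into two parts, with no morphisms from the second part to the first. Replace one part by a subdivision of it, and let π be the identity on the other part. Define morphisms between the parts by Hom(x,y) = 𝒜(πx,πy). The resulting category ℬ is a subdivision of 𝒜.*

*Proof.* Let (ℬ′,π′) be the given subdivision, with chain (M_j). Let ι: perf ℬ′ → perf ℬ be the fully faithful termwise extension.

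The complex ιM_j restricts to M_j on ℬ′. Its value at an unchanged object c is RHom(P_c, π_!ιM_j), which lies in degree zero by (S1). Hence ιM_j is a self-orthogonal module, and the exact sequences of the chain remain exact.

For unchanged c we have π^*P_c = P_c. Thus (1) gives Ext^{>0}(ιM_j,P_c) = 0, and the modules ιM_j ⊕ ⊕_c P_c form a chain satisfying (S1).

For a in the replaced part, the counit of π′ gives an isomorphism π_!ιπ′^*P_a → P_a. Its adjoint is an isomorphism on ℬ′ and, by the formula above, at every c. This proves (S2). ∎

## 3. Barycentric subdivision

A finite poset S defines a category ℚS, with Hom(x,y) = ℚ for x ≤ y and zero otherwise. We order sets of subsets by **reverse inclusion**.

**Proposition 4.** *For every finite poset S, the Boolean lattice category ℚ2^S is a subdivision of ℚS.*

*Proof.* First, adjoining a maximal or minimal element m to a poset gives a subdivision, with π(m) = 0. If m is maximal, then π^*P_a = P_a. If m is minimal, the same holds unless m < a. In that case π^*P_a = P_a/P_m, and Lemma 2 applies with w = m and z = 0.

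Enumerate S as p₁,…,p_h compatibly with its order, put I_j = {p₁,…,p_j}, and adjoin a greatest element ∞. Let S_j consist of the pairs (τ,p) where τ ⊂ I_j is totally ordered (possibly empty), p ∈ (S∪{∞})∖I_j, and τ < p. Order it by

(τ′,p′) ≤ (τ,p) if and only if τ′ ⊃ τ and p′ ≤ p.

Then S₀ = S∪{∞}, and S_h is the poset of totally ordered subsets of S. The latter is obtained from 2^S by successively deleting minimal elements. It remains to show that ℚS_{j+1} subdivides ℚS_j.

Put u = p_{j+1}. Define a monotone map π: S_{j+1} → S_j by

π(τ,p) = (τ,p) and π(τ∪{u},p) = (τ,u), for τ ⊂ I_j.

For x = (τ,p) ∈ S_j, the module π^*P_x is the constant module ℚ on U = π⁻¹{y : y ≤ x}. There are three cases.

- If p = u, then U is the set of elements below (τ∪{u},∞).
- If p ≠ u and the relation τ < u < p fails, then U is the set of elements below (τ,p).
- If τ < u < p, then U is the union of the sets below b = (τ,p) and z = (τ∪{u},∞). Their intersection is the set below w = (τ∪{u},p), and πw = πz.

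Lemma 2 applies in each case, using the Mayer–Vietoris sequence in the third. ∎

## 4. Triangulating a projective resolution

We use the following consequence of the Freudenthal suspension theorem and Serre's finiteness theorem [Se].

**(Serre)** Let d ≥ 2, let L be a finite complex of dimension at most 2d−2, and let W be a finite wedge of d-spheres. Every linear map H_d(L;ℚ) → H_d(W;ℚ) has a nonzero multiple induced by a continuous map L → W.

Simplicial complexes are taken to contain the empty simplex. Given a simplicial complex Γ and an integer r, write C(Δ) for the rational chain complex of Δ relative to Δ∩Γ, with the simplex σ placed in degree |σ|−r.

The next result is related to the realization of persistence modules in [CZ]. We also need to control the homology in all other degrees.

**Proposition 5.** *Let N be a left ℚS-module. There are a finite set V, an integer r, a simplicial complex Γ ⊂ 2^V and an increasing family of simplicial complexes Δ_p ⊂ 2^V, indexed by p ∈ S, such that:*

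- *(a) Γ contains all sets with fewer than r elements, and V ∉ Γ;*
- *(b) the complexes C(2^σ), for σ ⊂ V, and C(Δ_p), for p ∈ S, have homology only in degree zero;*
- *(c) H₀C(Δ_p) ≅ N(p), naturally in p.*

*Proof.* Adjoin a least and a greatest element, at which N is zero; they can be forgotten at the end. Enumerate the poset compatibly as p₀,…,p_h and fix d ≥ h+2.

*Step 1.* We construct complexes Δ_p and cocycles φ_p ∈ Z^d(Δ_p;N(p)) with the following properties.

1. Every simplex σ has a *birthplace* b(σ), meaning that σ ∈ Δ_p exactly when b(σ) ≤ p.
2. Δ_{p_i} has dimension at most d+i and is homotopy equivalent to a wedge of d-spheres.
3. φ_p induces an isomorphism H_d(Δ_p;ℚ) → N(p). For q ≤ p, its restriction to Δ_q is N(q→p)∘φ_q.

Let Δ_{p₀} be a point. For p = p_i with i > 0, put L = ⋃_{q<p} Δ_q. By (1) and (3), the cocycles N(q→p)∘φ_q agree on common simplices. They therefore glue to a cocycle φ on L.

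Let W be a triangulated wedge of dim N(p) spheres of dimension d. Since dim L ≤ 2d−2, (Serre) gives a map f: L → W and an isomorphism H_d(W;ℚ) ≅ N(p) whose composite on homology is induced by φ. The nonzero multiple is absorbed into this isomorphism.

Choose simplicial approximations L ← sd^t L → W of the identity and of f. Let Δ_p be their double simplicial mapping cylinder, using new vertices outside L. It contains L as a full subcomplex and has dimension at most d+i. The inclusion L ⊂ Δ_p is homotopy equivalent to f. Every simplex outside L has a new vertex, and we give it birthplace p.

The isomorphism H_d(Δ_p;ℚ) ≅ N(p) defines a cohomology class restricting to [φ]. Changing a representative by a coboundary gives a cocycle φ_p that restricts exactly to φ. This completes the induction.

*Step 2.* By (1), the augmented simplicial chain groups C_i: p ↦ C_i(Δ_p;ℚ) are projective left modules, with one indecomposable summand for each i-simplex. By (2), the complex they form is exact below degree d. Hence ∂C_d is projective.

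By (†), there is a set Θ of d-simplices whose span F ⊂ C_d maps isomorphically onto ∂C_d. Thus C_d = ker ∂ ⊕ F. Evaluating at the greatest element shows that no nonzero linear combination of elements of Θ is a cycle.

Put r = d+1. Let V contain all the vertices and have more than r elements, and set

Γ = Θ ∪ {σ ⊂ V : |σ| < r}.

Then (a) holds. Up to a shift, C(Δ) is the simplicial chain complex of Δ in dimensions at least d, modulo the span of Θ∩Δ. This span contains no nonzero cycle, so H_iC(Δ) = H_{d+i}(Δ;ℚ) for i > 0. This gives (b). Finally, C_d = ker ∂ ⊕ F gives H₀C(Δ_p) = H_d(Δ_p;ℚ), which proves (c). ∎

## 5. Subdividing directed categories

**Proposition 6.** *For every left ℚS-module N, the category ℚS⟨N⟩ has a subdivision of the form ℚS′, with S′ a finite poset.*

*Proof.* Take the data of Proposition 5. Put Σ = 2^V∖Γ and m = |V|−r. Define

S′ = (S×Σ) ⊔ {ω}, where ω < (p,σ) if and only if σ ∈ Δ_p.

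This is a poset because the Δ_p are simplicial complexes that increase with p.

*Step 1: an exceptional module over ℚΣ.* Let G be the complex with terms G_i = ⊕_{σ∈Σ, |σ|=r+i} P_σ, for 0 ≤ i ≤ m, and the simplicial differential. Its value at ρ ∈ Σ is C(2^ρ). By (b), it resolves the module E given by E(ρ) = H₀C(2^ρ).

Put E_j = coker(G_{j+1} → G_j). Thus E₀ = E, E_m = P_V, and there are exact sequences

0 → E_{j+1} → G_j → E_j → 0.

For τ ∈ Σ, all supersets of τ lie in Σ. So Hom(G,P_τ) is, up to shift and signs, the augmented cochain complex of the simplex on V∖τ. It is exact if τ ≠ V, and equals ℚ[−m] if τ = V. The exact sequences then give RHom(E,E_j) = ℚ[−j]. In particular, RHom(E,E) = ℚ.

Dimension shifting gives Extⁱ(E_j,−) = Ext^{i+j}(E,−) for i > 0. Hence

Extⁱ(E_j,P_τ) = Extⁱ(E_j,E_j) = Extⁱ(E_j,E) = 0 for i > 0 and τ ≠ V.  (2)

*Step 2: the chain.* Let X_{p,j} be the complex over ℚS′ obtained from G_m → … → G_j by replacing P_σ with P_{(p,σ)}. Its last term is placed in degree zero.

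On S×Σ, this complex resolves P_p ⊠ E_j. Its value at ω is the corresponding truncation of C(Δ_p). By (b), X_{p,j} is therefore quasi-isomorphic to a module, which we denote by the same symbol.

For j = m, m−1, …, 0, consider

P_ω ⊕ ⊕_{p, τ≠V} P_{(p,τ)} ⊕ ⊕_p X_{p,j}.

These modules are self-orthogonal by (2), the Künneth formula and Hom(P_{(p,σ)},P_ω) = 0. The first is the sum of all indecomposable projectives. The exact sequences

0 → X_{p,j+1} → ⊕_{|σ|=r+j} P_{(p,σ)} → X_{p,j} → 0, for j < m,

show that they form a chain. Append P_ω ⊕ ⊕_p X_{p,0} as its last term.

*Step 3: the functor.* Define

π(ω) = ω, π(p,σ) = E(σ)^∨ ⊗ p,

where ∨ denotes the dual vector space. On S×Σ, the functor acts on morphisms through the duals of the structure maps of E. It sends the morphism ω → (p,σ) to the element of Hom(E(σ),N(p)) induced by the inclusion 2^σ ⊂ Δ_p. The naturality in (c) shows that π is a functor.

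We have π_!X_{p,j} ≅ RHom(E_j,E)^∨ ⊗ P_p. By (2), this is projective, proving (S1).

For j = 0, evaluation at id_E gives an isomorphism π_!X_{p,0} → P_p. Its adjoint X_{p,0} → π^*P_p is the identity of P_p ⊠ E on S×Σ, and is the isomorphism (c) at ω. Also π^*P_ω = P_ω. This proves (S2). ∎

**Theorem 7.** *Every directed ℚ-linear category has a subdivision of the form ℚ2ⁿ.*

*Proof.* By Lemma 1 and Proposition 4, it suffices to find a subdivision by a poset. We induct on the number of objects; the case of one object is trivial.

Removing the first object writes the category as 𝒜⟨N⟩. By induction, 𝒜 has a subdivision (ℚS,π). By Lemma 3, ℚS⟨N∘π⟩ subdivides 𝒜⟨N⟩. Now apply Proposition 6. ∎

## 6. Fano hosts

For dg categories, write 𝓔 ↪ 𝒟 if 𝓔 is quasi-equivalent to a full dg subcategory of perf 𝒟. This gives an embedding perf 𝓔 → perf 𝒟. The relation is transitive and is preserved by field extension.

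The construction 𝒟⟨N⟩ makes sense for a left dg module N over any field. Up to quasi-equivalence, it depends only on the quasi-isomorphism class of N. Tensor products below are derived, and subscripts ℚ̄ and K denote extension of scalars.

For X ∈ perf 𝒟, regarded as an object of perf 𝒟⟨N⟩, we have

RHom(P_ω,X) = X ⊗_𝒟 N, RHom(X,P_ω) = 0.  (3)

### 6.1. Reduction to ordinary categories over ℚ

**Lemma 8.** *Let Λ and 𝒞 be ordinary directed categories over a field.*

- *(a) Suppose 𝓔 is a directed dg category, 𝓔 ↪ Λ, and N is a left dg 𝓔-module with finite-dimensional total cohomology. Then 𝓔⟨N⟩ ↪ Λ⟨N′⟩ for a bounded complex N′ of left Λ-modules.*
- *(b) If E ∈ perf 𝒞 is exceptional and F is a bounded complex of left Λ⊗𝒞-modules, then Λ⟨E ⊗_𝒞 F⟩ ↪ (Λ⊗𝒞)⟨F⟩.*
- *(c) For every bounded complex N of left Λ-modules, there are a directed category 𝒞 defined over the prime field and a left Λ⊗𝒞-module F such that Λ⟨N⟩ ↪ (Λ⊗𝒞)⟨F⟩.*

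*Proof.* (a) Identify 𝓔 with a full subcategory of perf Λ, with objects X_a. Since 𝓔 is directed, N is perfect. Let N′ be its image under the tensor functor sending 𝓔(a,−) to the left module λ ↦ RHom(X_a,P_λ). Then N′ is perfect. The natural map X_− ⊗_Λ N′ → N is a quasi-isomorphism for representable N, hence for perfect N. Apply (3).

(b) The objects P_λ ⊠ E span a copy of Λ. Apply (3) to them.

(c) Write N as N_t → … → N_s. Let 𝒞 be given by the quiver t → t−1 → … → s, with all paths of length two equal to zero. The complex N is the same thing as a left Λ⊗𝒞-module F. The complex E = (P_t → … → P_s) is a shifted resolution of a simple 𝒞-module, so it is exceptional. Since E ⊗_𝒞 F = N, part (b) applies. ∎

The next lemma removes algebraic irrationalities. Its final truncation is modelled on Wall's finiteness argument; compare [Ef].

**Lemma 9.** *Let Λ be an ordinary directed category over ℚ, let K be a number field, and let N be a left Λ_K-module. There are an ordinary directed category 𝒞 over ℚ and a bounded complex F of left Λ⊗𝒞-modules, also over ℚ, such that*

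Λ_K⟨N⟩ ↪ ((Λ⊗𝒞)⟨F⟩)_K.

*Proof.* We may assume that K = ℚ(α) has degree δ ≥ 2. Let f(x,y) be the homogenized minimal polynomial of α, and put R = ℚ[x,y]/(f). Over K, write f = ℓg with ℓ = x−αy. Then g(α,1) ≠ 0.

Choose h ≥ max(1, gl.dim Λ_K) and m with 2m > h. Put D = mδ. Let 𝒞 have objects 0,…,D, with Hom(i,j) = R_{j−i}.

Over 𝒞_K, consider the complex

E = (P₀ → … → P_{D−δ−1} → P_{D−δ} → P_{D−1} → P_D)

in homological degrees 2m,…,0. Starting from the right, its maps are ℓ, g, ℓ, …, g.

Its value at an object i is the degree D−i part of the periodic free resolution of R_K/(ℓ). Hence E resolves the module with value K at every object, on which x acts by α and y by 1. It follows that RHom(E,E) is a complex K → K → … → K with 2m+1 terms, whose maps are alternately 0 and g(α,1). So E is exceptional.

Let Ñ be the left Λ⊗𝒞-module with Ñ(λ,i) = N(λ), viewed as a ℚ-vector space, on which x acts by α and y by 1. Every term of E ⊗ Ñ_K is K ⊗_ℚ N. The values of this module are free over K ⊗_ℚ K = K[x]/(f(x,1)), and the differentials are alternately ℓ(x,1) and g(x,1). Therefore

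H₀(E ⊗ Ñ_K) = N, and H_i(E ⊗ Ñ_K) = 0 for 0 < i < 2m.

Take a projective resolution F_• of Ñ over Λ⊗𝒞, and put G_i = H₀(E) ⊗_{𝒞_K} (F_i)_K. The complex G_• computes E ⊗ Ñ_K. Since H₀(E) is one-dimensional at every object, each indecomposable summand of F_i gives one indecomposable projective summand of G_i.

The kernel Z of G_h → G_{h−1} is projective by the choice of h. It is the image of G_{h+1}, since h < 2m. By (†), some sum F′ of indecomposable summands of F_{h+1} gives a summand of G_{h+1} that maps isomorphically onto Z.

The complex F = (F′ → F_h → … → F₀) is defined over ℚ and satisfies E ⊗ F_K ≃ N. Apply Lemma 8(b). ∎

**Proposition 10.** *For every directed dg category 𝓔 over ℚ̄, there is an ordinary directed category Λ over ℚ with 𝓔 ↪ Λ_ℚ̄.*

*Proof.* Induct on the number of objects, writing 𝓔 = 𝓔′⟨N⟩. We obtain embeddings

𝓔 ↪ (Λ₁)_ℚ̄⟨N₁⟩ ↪ (Λ₂)_ℚ̄⟨N₂⟩ ↪ (Λ₃⟨N₃⟩)_ℚ̄ ↪ (Λ₄⟨N₄⟩)_ℚ̄,

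with every Λ_i ordinary and directed over ℚ, as follows.

1. The inductive hypothesis and Lemma 8(a) give a bounded complex N₁ over ℚ̄.
2. Lemma 8(c) gives a module N₂. Being finite-dimensional, it is defined over a number field.
3. Lemma 9 gives a bounded complex N₃ over ℚ.
4. Lemma 8(c), applied over ℚ, gives a module N₄.

The category Λ₄⟨N₄⟩ is ordinary and directed. ∎

### 6.2. Proof of Theorem A

Let Z ⊂ 𝔽 be the exceptional curve. The sequences

0 → 𝒪 → 𝒪(Z) → 𝒪_Z(−1) → 0 and 0 → 𝒪(−Z) → 𝒪 → 𝒪_Z → 0

give RHom(𝒪,𝒪(Z)) = ℂ and RHom(𝒪(Z),𝒪) = 0. By the Künneth formula, the 2ⁿ external products of these two line bundles form a strong exceptional collection on 𝔽ⁿ, with endomorphism algebra ℂ2ⁿ. Thus perf ℂ2ⁿ embeds into Dᵇ(𝔽ⁿ). Together with Proposition 10 and Theorem 7, this proves the "if" direction.

The converse follows from a standard fact: *if Y is smooth and projective over ℚ̄, every exceptional object E on Y_ℂ is defined over ℚ̄.* Here is the argument.

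Spread E out to a perfect complex Ẽ on Y×U, where U is the spectrum of a finitely generated ℚ̄-subalgebra of ℂ. By semicontinuity, there is a point u ∈ U(ℚ̄) whose fibre E₀ satisfies Ext¹(E₀,E₀) = 0.

A minimal model at u of the perfect complex RHom(E₀⊠𝒪_U, Ẽ) then has no term in degree one. So id_{E₀} lifts to a morphism E₀⊠𝒪_U → Ẽ near u. Since Y is proper, this morphism is invertible over a neighbourhood of u. That neighbourhood contains the generic point, so E ≅ (E₀)_ℂ. ∎

### 6.3. Proof of Corollary B

By the fact just proved, a full exceptional collection on the variety is defined over ℚ̄. Theorem A therefore applies. Smooth projective toric varieties are defined over ℚ and have full exceptional collections by Kawamata's theorem [Ka]. Rational surfaces have them by the projective bundle and blow-up formulas. ∎

### 6.4. Proof of Corollary C

Krah [Kr] gives thirteen explicit line bundles on the blow-up X of ℙ² at ten general points. They form an exceptional collection that is not full. We check that the points can be chosen rational.

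The tuples of distinct points for which these bundles form an exceptional collection make up a nonempty open subset U ⊂ (ℙ²)¹⁰, by semicontinuity. In the family over U, mutate the sum of the standard full exceptional collection through Krah's collection. Krah's collection is full on a fibre exactly when the resulting perfect complex vanishes on that fibre. This is an open condition. Since U is irreducible and the condition fails for general points, it fails everywhere on U.

Rational points are Zariski dense in (ℙ²)¹⁰, so we may take X to be defined over ℚ. We have K₀(X) = ℤ¹³, and the total Hochschild homology of X has dimension 13. By additivity, the orthogonal complement of the collection is a phantom.

By Corollary B, Dᵇ(X) embeds into Dᵇ(𝔽ⁿ) for some n. Pullback along projections gives embeddings for all larger n. The image is admissible because X is smooth and projective. Hence the phantom is admissible in Dᵇ(𝔽ⁿ). ∎

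## 7. Proof of Theorem D

A *tilting module* means a self-orthogonal module of finite projective dimension that generates the perfect derived category. Tilting modules and their endomorphism algebras are compatible with field extension. So in Steps 1 and 2 we take k = ℚ.

**Step 1: removing oriented cycles.** Let J = rad A, with J^L = 0, and let e_i be the vertex idempotents. We use a version of Auslander's construction, as in [KuL]. Define a category 𝒜 with objects (i,s), for 1 ≤ s ≤ L, and

Hom((i,s),(j,t)) = e_j (J^{max(s−t,0)}/J^s) e_i.

Composition is multiplication. The sum of the objects (i,L) has endomorphism algebra A.

Order the objects by nondecreasing s. We show by induction that the full subcategory on every initial segment has a directed subdivision.

Let v = (j,t) be the last object of the segment, and let 𝒢 be the full subcategory on the preceding objects. Put u = (j,t−1), or u = 0 if t = 1. Let ι: u → v be induced by e_j. From the formula for morphisms, composition with ι gives isomorphisms

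Hom(x,u) ≅ Hom(x,v) for x ∈ 𝒢, and ℚ·id_v ⊕ Hom(v,u) ≅ End(v).  (4)

Form a category with three consecutive parts 𝒢⁻, {v}, 𝒢⁺, where 𝒢⁻ and 𝒢⁺ are copies of 𝒢. Put End(v) = ℚ. Forward morphisms between parts are as in 𝒜, and backward morphisms are zero. Let π forget the signs.

For x ∈ 𝒢, we have π^*P_x = P_{x⁺}. There is also a sequence

0 → P_{u⁻} → P_v ⊕ P_{u⁺} → π^*P_v → 0,

whose first map is (ι,−id_u). It is split exact at the objects of 𝒢⁻, and exact at v and on 𝒢⁺ by (4). By Lemma 2, π is a subdivision.

Using the inductive hypothesis and Lemma 3, replace 𝒢⁻ and then 𝒢⁺ by directed subdivisions. The result is directed, which completes the induction.

By Theorem 7, 𝒜 has a subdivision ℚ2ⁿ. The last term of its chain therefore has a summand with endomorphism algebra A.

**Step 2: completion.** We show that every term of a chain lies in add T for some tilting module T, by iterating Bongartz's argument [Bo]. This is clear for M₀.

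Suppose that M_j ∈ add T, and put M = M_{j+1}. The defining exact sequence gives Ext^{>0}(T,M) = 0 and Ext^{>1}(M,T) = 0. Choose a universal extension

0 → T → U → M^c → 0,

so that Hom(M,M^c) → Ext¹(M,T) is surjective.

The long exact sequences give Ext^{>0}(T⊕M, U⊕M) = 0. Since U is an extension of M^c by T, the module U⊕M is self-orthogonal. It generates T, so it is tilting.

This proves that A ≅ eBe with B = End(T). Tensoring T with the regular module of k2¹ increases n by one, so all large n occur.

**Step 3: the consequences.** The algebra k2¹ is the path algebra of type A₂, whose Serre functor satisfies ν³ ≅ [1]. Its n-th tensor power k2ⁿ therefore satisfies ν³ ≅ [n]. The derived equivalent algebra B has the same property and finite global dimension. This proves (1).

By [CDIM, Theorem 1.3], over a perfect field, the r-fold trivial extensions of a fractionally Calabi–Yau algebra of finite global dimension are periodic. The 2-fold trivial extension of B contains B as an idempotent subalgebra. This proves (2).

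By [CIM, §3.2], if B has finite global dimension and ν^ℓ ≅ [m], where ℓ ≥ 2 and ℓ+m−2 ≥ 1, then the replicated algebra B^{(ℓ−2)} is (ℓ+m−2)-representation-finite, of global dimension at most ℓ+m−2. For ℓ = 3, this is the 2×2 triangular matrix algebra with diagonal entries B and off-diagonal entry Hom_k(B,k). Taking m = n proves (3). ∎
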